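\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\per}{\mathrm{per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{The Thermodynamic Limit of Hartree-Fock Theory\\ for Dense and Dilute Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the conjecture, going back to Catto, Le Bris and Lions, that the Hartree-Fock energy per cell of a large Coulomb crystal converges to the minimum of the periodic Hartree-Fock functional. We show that it is false. On cubic lattices of small spacing it fails for every nuclear charge and every number of spin states. For unit nuclear charges and spinless electrons with kinetic energy $-\Delta$, it fails for every spacing up to and including $1$. In this last model the conjectured identity does hold at large spacing, where the ground state is unique and periodic.
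\end{abstract}

\section{Introduction}

Hartree-Fock computations for solids usually assume that the electrons have the periodicity of the nuclei. To justify this one has to show that the periodic model is the limit of large finite crystals. Catto, Le Bris and Lions did so for the reduced Hartree-Fock model, which has no exchange term and is convex \cite{CLL}. For the full model they defined the periodic functional, showed that it has a minimizer, and gave arguments in favor of its minimum being the limit of the energy per cell. To our knowledge this identity has been neither proved nor disproved for any Coulomb crystal.

We show that the identity fails at high density, and we exhibit a crystal for which it holds at low density. In each case the decisive question is whether the bands of the Fock operator are completely filled.

Consider nuclei of charge $Z\in\N$ on the lattice $\alpha\Z^3$, and electrons with $q$ spin states and kinetic energy $-\Delta$. After rescaling, the lattice is $\Z^3$ and the spacing $\alpha>0$ becomes a coupling constant. With nuclei at the points of $\Lambda_N=\{1,\dots,N\}^3$, the energy is
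\[
E_N(\gamma)=\tr(-\Delta\gamma)+\alpha\bigg[-\sum_{n\in\Lambda_N}\int\frac{Z\rho_\gamma(x)}{|x-n|}\,dx
+\frac12\iint\frac{\rho_\gamma(x)\rho_\gamma(y)-|\gamma(x,y)|^2}{|x-y|}\,dxdy
+\frac12\sum_{n\neq n'}\frac{Z^2}{|n-n'|}\bigg].
\]
Here $\gamma$ is an operator on $L^2(\R^3;\C^q)$ with kernel $\gamma(x,y)$ and density $\rho_\gamma$. Let $I_N$ be the infimum of $E_N$ subject to $0\le\gamma\le1$ and $\tr\gamma=ZN^3$. By \cite{Lieb}, this is also the infimum over Slater determinants.

We write $\fint$ for the mean of a periodic function and $\tau$ for the trace per unit volume. For $L\in\N$ let $\cS_L$ be the set of operators $0\le\gamma\le1$ that commute with the translations by $L\Z^3$ and satisfy $\tau((1-\Delta)\gamma)<\infty$. We call $\gamma$ \emph{neutral} if $\tau(\gamma)=Z$. The energy per cell of a neutral $\gamma\in\cS_L$ is
\[
\EE(\gamma)=\tau(-\Delta\gamma)+\alpha\Big[-Z\fint G\rho_\gamma+\frac12D(\rho_\gamma)-\frac12X(\gamma)+\frac{Z^2M}2\Big],
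\]
where $G(x)=\sum_{0\ne k\in2\pi\Z^3}4\pi|k|^{-2}e^{ik\cdot x}$, $M=\lim_{x\to0}(G(x)-|x|^{-1})$, and
\[
D(f)=\sum_{0\neq k\in\frac{2\pi}L\Z^3}\frac{4\pi}{|k|^2}\Big|\fint f(x)e^{-ik\cdot x}dx\Big|^2,\qquad
X(\gamma)=\fint dx\int_{\R^3}\frac{|\gamma(x,y)|^2}{|x-y|}\,dy .
\]
For $L=1$ this is the periodic functional of \cite{CLL,GL}, with the Madelung constant included. Let $I_\per$ be its minimum over the neutral elements of $\cS_1$. The conjectured identity is
\begin{equation}\label{conj}
\lim_{N\to\infty}N^{-3}I_N=I_\per .
\end{equation}

\begin{theorem}\label{main1}
For all $Z,q\in\N$ there is an $\alpha_0>0$ with the following property. If $0<\alpha\le\alpha_0$, then there exist $L\in\N$ and a neutral $\gamma\in\cS_L$ such that
\begin{equation}\label{strict}
\limsup_{N\to\infty}N^{-3}I_N\le\EE(\gamma)<I_\per .
\end{equation}
For $Z=q=1$ one may take $\alpha_0=1$.
\end{theorem}

Theorem~\ref{main1} follows from a criterion that is valid at every density. Let $P$ be a minimizer for $I_\per$. Its Fock operator is
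\[
H=-\Delta+\alpha(-ZG+G*\rho_P-K_P),
\]
where $G*\rho_P$ is a convolution over the unit cell and $K_P$ has the kernel $P(x,y)/|x-y|$. There is a Fermi level $\mu\in\R$ such that
\begin{equation}\label{EL}
\chi_{(-\infty,\mu)}(H)\le P\le\chi_{(-\infty,\mu]}(H).
\end{equation}
Let $\eps_1(\xi)\le\eps_2(\xi)\le\dots$ be the band functions of $H$, and set $\eps_0=-\infty$. We say that $\xi_0\in\R^3$ is a \emph{tip} of the Fermi sea in the direction of the unit vector $n$ if, for some $j$ with $\inf\eps_j<\mu$,
\[
\eps_{j-1}(\xi_0)<\mu=\eps_j(\xi_0),\qquad
\eps_j(\xi)>\mu\quad\text{for all $\xi$ near $\xi_0$ with }(\xi-\xi_0)\cdot n>0 .
\]
The eigenvalue $\eps_j(\xi_0)$ may be degenerate, and no regularity of the Fermi surface is assumed.

\begin{theorem}\label{main2}
Let $Z,q\in\N$ and $\alpha>0$. If the Fermi sea of some periodic minimizer has tips in two opposite directions, then \eqref{strict} holds for some $L$ and some neutral $\gamma\in\cS_L$.
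\end{theorem}

A spinless hydrogen atom has a closed shell. The next theorem shows that a dilute crystal of such atoms satisfies \eqref{conj}. Hence the restriction on $\alpha$ in Theorem~\ref{main1} cannot be removed. We write $\|A\|_\tau=\tau(A^*A)^{1/2}$.

\begin{theorem}\label{main3}
Let $Z=q=1$ and let $\alpha$ be sufficiently large. Then \eqref{conj} holds. The periodic minimizer $P$ is unique, and for all $L$ and all neutral $\gamma\in\cS_L$,
\begin{equation}\label{coercive}
\EE(\gamma)\ge I_\per+\frac{\alpha^2}{40}\|\gamma-P\|_\tau^2 .
\end{equation}
If $\gamma_N$ is admissible for $I_N$ and $E_N(\gamma_N)=I_N+o(N^3)$, then
\[
N^{-3}\iint_{[0,N]^3\times[0,N]^3}|\gamma_N(x,y)-P(x,y)|^2\,dxdy\to0 .
\]
\end{theorem}

We do not locate the transition between the two regimes. In particular, our explicit bound does not reach $\alpha=2$, which corresponds to the kinetic energy $-\Delta/2$ on $\Z^3$ used in \cite{GL}.

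Theorem~\ref{main3} was suggested by the work of Griesemer and Hantsch on closed shell atoms \cite{GH}. They scale the electron repulsion into a perturbation and bound the eigenvalues of the Fock operator uniformly in the unknown state. This identifies the occupied shells. A Hilbert-Schmidt estimate for spectral projections then gives uniqueness, and hence symmetry. In a dense crystal a part similar to that of their small parameter $1/Z$ is played by $\alpha$. Uniform eigenvalue bounds now show that the Fermi level cuts through a band and that the Fermi sea has two opposite tips. Near a tip, we control the band projections by the estimate of \cite{GH} and reduce \eqref{EL} to a fixed point equation for a matrix valued function. An iteration over scales shows that the Fermi surface is flat there, up to an error $|\xi-\xi_0|^{1+\sigma}$. Two parallel flat pieces are enough for a density wave to lower the energy. For large $\alpha$ the eigenvalue bounds show instead that the lowest band is isolated and filled, and a Hilbert-Schmidt estimate gives uniqueness in every supercell.

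The density wave mechanism is due to Overhauser \cite{Ov}, who found it in the homogeneous electron gas. See \cite{DBBH,GHL} for bounds on the energy gain in that model. There the reference state is explicit and its Fermi surface is a sphere. In a crystal one has to improve on a minimizer that is not known explicitly, and this is why the regularity of its Fermi surface matters. The scalar version of our local equation is of the type studied in \cite{AS} as the fractional unstable obstacle problem, at the exponent $s=1/2$. Ghimenti and Lewin analyzed the equation \eqref{EL} and proved that the bands are H\"older continuous \cite{GL}. Hainzl, Lewin and Solovej proved that the grand canonical Hartree-Fock energy of a confined crystal has a thermodynamic limit, and they note that its identification with the periodic minimum had not been established \cite{HLS2}. Our trial states are confined to the crystal, so Theorem~\ref{main1} applies to their limit too. Periodicity is known to break in density functional models with a large coefficient in front of a local exchange term \cite{Ri,GLN}. The control of the exchange term by a spectral gap, which we use for Theorem~\ref{main3}, goes back to \cite{BBHS,HLS1}.

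Section~2 fixes the notation and contains the eigenvalue bounds. Section~3 establishes the flatness of the Fermi surface at a tip. Theorems~\ref{main1} and~\ref{main2} are proved in Section~4, and Theorem~\ref{main3} in Section~5. The Appendix shows how periodic states yield trial states for finite crystals.

\section{Notation and Band Estimates}

Throughout, $P$ is a minimizer for $I_\per$, and $H,\mu$ are as in \eqref{EL}. For the existence of $P$ and for \eqref{EL} see \cite{CLL,GL} and the remark at the end of the Appendix. By the Hoffmann-Ostenhof inequality $\fint|\nabla\sqrt{\rho_\gamma}|^2\le\tau(-\Delta\gamma)$, every $\gamma\in\cS_L$ has a density in $L^3_{\rm loc}$. If $P+Q\in\cS_L$ is neutral, then
\begin{equation}\label{expand}
\EE(P+Q)-\EE(P)=\tau((H-\mu)Q)+\frac\alpha2\big(D(\rho_Q)-X(Q)\big).
\end{equation}

Let $\Theta_k$ denote multiplication by $e^{ik\cdot x}$, and let $\Gamma^*=[-\pi,\pi]^3$. A $\Z^3$-periodic operator $A$ has Bloch fibers $A_\xi$, $\xi\in\R^3$, acting on $L^2(\R^3/\Z^3;\C^q)$. They satisfy $A_{\xi+k}=\Theta_k^*A_\xi\Theta_k$ for $k\in2\pi\Z^3$, and $\tau(A)=(2\pi)^{-3}\int_{\Gamma^*}\tr A_\xi\,d\xi$. The fibers of $-\Delta$ are $(-i\nabla+\xi)^2$, with eigenvalues $\lambda_1(\xi)\le\lambda_2(\xi)\le\dots$. The Fourier representation of $1/|x|$ gives
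\begin{equation}\label{K}
(K_A)_\xi=\frac1{2\pi^2}\int_{\R^3}\frac{A_\eta}{|\xi-\eta|^2}\,d\eta,\qquad X(A)=\tau(A^*K_A).
\end{equation}
If $A\geq0$, then diagonalizing $A_\eta$ and summing over $\eta+2\pi\Z^3$ by Parseval's identity gives
\begin{equation}\label{Parseval}
(2\pi)^{-3}\int_{\R^3}A_\eta\,d\eta\le\rho_A
\end{equation}
in the sense of forms.

\begin{proposition}\label{eigenvalues}
For every neutral $\gamma\in\cS_1$,
\begin{equation}\label{UK}
0\le K_\gamma\le G*\rho_\gamma+2+\frac{\pi Z}3 .
\end{equation}
In particular $|\eps_j(\xi)-\lambda_j(\xi)|\le C\alpha(1+\lambda_j(\xi))$, with $C$ depending only on $Z$.
\end{proposition}

\begin{proof}
The lower bound follows from \eqref{K}. For the upper bound we split the Coulomb potential into a nonnegative part and a part of positive type, as in \cite{LN}. We do so by means of the function
\[
F(r)=\Big(\frac{\sin\pi r}\pi\Big)^2\Big(\frac2r+\sum_{m\in\Z}\frac{\operatorname{sgn}m}{(r-m)^2}\Big).
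\]
By \cite[Lemma~5, Theorem~6]{Va}, we have $|F|\le1$ and $F'(r)=2\int_{-1}^1f(t)e^{2\pi itr}dt$, where
\[
f(t)=\pi t(1-|t|)\cot\pi t+|t|\ge0 .
\]
Set $f(t)=0$ for $|t|\geq1$. Then $w_1(x)=F(|x|)/|x|$ has the Fourier transform $4\pi|k|^{-2}f(|k|/2\pi)\ge0$, and $w_1(0)=2$. Hence the operator with kernel $w_1(x-y)\gamma(x,y)$ is twice an average of the operators $\Theta_k\gamma\Theta_k^*$, and so it is bounded by $2$.

The function $w_2=1/|x|-w_1$ is nonnegative. Since $|\gamma(x,y)|^2\le\rho_\gamma(x)\rho_\gamma(y)$, the operator with kernel $w_2(x-y)\gamma(x,y)$ is bounded above by the potential $\int_{\R^3} w_2(x-y)\rho_\gamma(y)dy$. The Fourier transform of $w_2$ equals $4\pi/|k|^2$ for $|k|\ge2\pi$, and it equals $\pi/3$ at $k=0$. This potential is therefore exactly $G*\rho_\gamma+\pi Z/3$, which proves \eqref{UK}.

The last assertion follows from the min-max principle, because all translates of $|G|$ are bounded by $C(1-\Delta)$.
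\end{proof}

From now on $\omega(r)=r\log(1/r)$ for small $r>0$, and $\kappa=\alpha/(2\pi^2)$. Up to the end of Section~4, constants may depend on $\alpha$ and $P$.

\begin{lemma}\label{smooth}
Let $\xi_0\in\R^3$ and $r_0>0$. For $|x|<r_0$,
\[
H_{\xi_0+x}=-\Delta+S(x)-\kappa\int_{|y|<r_0}\frac{P_{\xi_0+y}}{|x-y|^2}\,dy,
\]
where $S$ is a smooth function with values in the bounded operators from $H^1$ to $L^2$. Locally uniformly in $\xi$, and for $\xi'$ near $\xi$,
\begin{equation}\label{loglip}
\|H_\xi-H_{\xi'}\|_{H^1\to L^2}\le C\omega(|\xi-\xi'|),\qquad
|\eps_j(\xi)-\eps_j(\xi')|\le C_j\,\omega(|\xi-\xi'|).
\end{equation}
\end{lemma}

\begin{proof}
By Hardy's inequality, $G$ and $G*\rho_P$ map $H^1$ to $L^2$. For $g\in L^2(\R^3)$, we obtain from $P_\eta^2\le P_\eta$, \eqref{Parseval} and $\rho_P\in L^3$ that
\[
\Big\|\int g(\eta)P_\eta\psi\,d\eta\Big\|\le\|g\|_2\Big(\int\langle\psi,P_\eta\psi\rangle\, d\eta\Big)^{1/2}\le C\|g\|_2\|\psi\|_{H^1}.
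\]
As an element of $L^2(dy)$, the function $1_{\{|y|>r_0\}}|x-y|^{-2}$ depends smoothly on $x$. This proves the first claim. The estimates \eqref{loglip} then follow from
\[
\int_{|y|<r_0}\big||x-y|^{-2}-|x'-y|^{-2}\big|\,dy\le C\omega(|x-x'|)
\]
and the min-max principle.
\end{proof}

In particular, $H_\xi$ is self-adjoint on $H^2$. Unit vectors in its spectral subspace for a fixed bounded interval are bounded in $H^2\subset L^\infty$, locally uniformly in $\xi$. We choose the fibers $P_\xi$ so that \eqref{EL} holds in every fiber.

\section{Flatness of the Fermi Surface}

We use the following estimate, in which $\|\cdot\|_2$ is the Hilbert-Schmidt norm.

\begin{proposition}[{\cite[Proposition~3.1]{GH}}]\label{GH}
Let $A,B$ be self-adjoint operators with a common domain and with only point spectrum in the bounded Borel set $\Omega$. Suppose that $\dist(\sigma(A)\cap\Omega,\sigma(B)\setminus\Omega)\ge\delta>0$, and likewise with $A$ and $B$ interchanged. Then
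\[
\delta^2\|\chi_\Omega(A)-\chi_\Omega(B)\|_2^2\le\|(A-B)\chi_\Omega(A)\|_2^2+\|(A-B)\chi_\Omega(B)\|_2^2 .
\]
\end{proposition}

Let $\xi_0$ be a tip in the direction $n$, belonging to the band $\eps_j$. In this section $x$ and $y$ are momenta measured from $\xi_0$, in orthonormal coordinates with $e_3=n$. Choose an open interval $\Omega\ni\mu$ whose closure contains no other eigenvalue of $H_{\xi_0}$. Set $\Pi(x)=\chi_\Omega(H_{\xi_0+x})$ and $\Pi_0=\Pi(0)$. By Proposition~\ref{GH} and \eqref{loglip}, there is a small $r_0>0$ such that
\begin{equation}\label{Pi}
\|\Pi(x)-\Pi_0\|\le C\omega(|x|)\le\tfrac12,\qquad|x|\le r_0 .
\end{equation}
Then $W(x)=\Pi(x)(\Pi_0\Pi(x)\Pi_0)^{-1/2}$ is unitary from $\ran\Pi_0$ onto $\ran\Pi(x)$, and it is continuous in $x$. On the finite dimensional space $\ran\Pi_0$ we define
\[
u(x)=W(x)^*(H_{\xi_0+x}-\mu)W(x),\qquad p(x)=W(x)^*P_{\xi_0+x}W(x).
\]
By \eqref{EL}, \eqref{loglip} and the definition of a tip,
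\begin{equation}\label{up}
\chi_{(-\infty,0)}(u)\le p\le\chi_{(-\infty,0]}(u),\qquad\|u(x)\|\le C\omega(|x|),\qquad u(x)>0\ \text{ if }x_3>0 .
\end{equation}
In particular $p(x)=0$ for $x_3>0$, and $u(x)\ge0$ for $x_3=0$.

\begin{proposition}\label{flat}
There are $A,\sigma>0$ such that $u(x)$ is negative definite whenever $|x|\le r_0$ and $x_3<-A|x|^{1+\sigma}$.
\end{proposition}

We first derive an equation for $u$. For a bounded function $f$ on $\{|y|<r_0\}$, extended by zero, let
\[
Rf(x)=\int\big(|x-y|^{-2}-|y|^{-2}\big)f(y)\,dy .
\]
Taylor's formula gives, for $|x|\le r\le r_0/2$,
\begin{gather}
Rf(x)=2x\cdot\int_{|y|>2r}\frac{y}{|y|^4}f(y)\,dy+O(e_f(r)),\label{Taylor}\\
e_f(r):=\sup_{|x|\le r}\int_{|y|<2r}\frac{\|f(y)\|}{|x-y|^2}\,dy+r^2\int_{|y|>2r}\frac{\|f(y)\|}{|y|^4}\,dy.\nonumber
\end{gather}
We always have $e_f(r)=O(r)$. If $\int_{|y|<r}\|f\|=o(r^3)$, then $e_f(r)=o(r)$.

\begin{lemma}\label{local}
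There is a triple $b=(b_1,b_2,b_3)$ of Hermitian matrices such that
\begin{equation}\label{fixed}
u(x)=b\cdot x-\kappa Rp(x)+O(|x|^{3/2}).
\end{equation}
\end{lemma}

\begin{proof}
Write $\omega=\omega(|x|)$ and $\Pi^\perp=1-\Pi(x)$. By \eqref{Pi}, $\Pi^\perp\Pi_0=O(\omega)$ and $\Pi_0\Pi(x)\Pi_0=\Pi_0+O(\omega^2)$. Moreover,
\[
\Pi_0(H_{\xi_0+x}-\mu)\Pi^\perp\Pi_0=\Pi_0(H_{\xi_0+x}-H_{\xi_0})\Pi^\perp\Pi_0=O(\omega^2).
\]
Since $\Pi(x)$ commutes with $H_{\xi_0+x}$ and $P_{\xi_0+x}$, it follows that
\[
u(x)=\Pi_0(H_{\xi_0+x}-H_{\xi_0})\Pi_0+O(\omega^2),\qquad
f(x):=\Pi_0P_{\xi_0+x}\Pi_0-p(x)=O(\omega^2).
\]
Thus $f(y)=O(|y|)$, and \eqref{Taylor} with $r=|x|$ shows that $Rf(x)$ is linear up to an error $O(|x|^{3/2})$. Now apply Lemma~\ref{smooth}.
\end{proof}

The deviation of the Fermi sea from a half space is measured by
\[
d(r)=\sup\big\{|x_3|:\ |x|\le r,\ x_3\le0,\ u(x)\text{ is not negative definite}\big\}.
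\]
The next lemma uses that $P$ is a minimizer and not only a solution of \eqref{EL}.

\begin{lemma}\label{blowup}
$d(r)=o(r)$ as $r\to0$.
\end{lemma}

\begin{proof}
By \eqref{Taylor} and \eqref{fixed}, for $|x|\le r$,
\[
u(x)=V(r)\cdot x+O(r),\qquad V(r)=b-2\kappa\int_{|y|>2r}\frac y{|y|^4}\,p(y)\,dy .
\]
From $u(\pm re_i)\ge0$ we get $V_i(r)=O(1)$ for $i=1,2$. The matrix $V_3(r)$ increases as $r$ decreases, because $p$ vanishes for $y_3>0$. It suffices to show that its lowest eigenvalue tends to $+\infty$.

Suppose it does not. By monotonicity and compactness there is a unit vector $a$ for which $\langle a,V_3(r)a\rangle$ has a finite limit $v$. Let $u_a=\langle a,ua\rangle$ and $p_a=\langle a,pa\rangle$. Then
\begin{equation}\label{finite}
\int|y_3||y|^{-4}p_a(y)\,dy<\infty .
\end{equation}
For every $\epsilon>0$ this gives
\[
\int_{|y|<r}p_a\le C\epsilon r^3+\frac1{\epsilon r}\int_{|y|<r}|y_3|p_a=C\epsilon r^3+o(r^3).
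\]
Hence $e_{p_a}(r)=o(r)$, and $u_a(x)=\langle a,V(r)a\rangle\cdot x+o(r)$ for $|x|\le r$. Since $u_a\ge0$ for $x_3\ge0$, we conclude that
\[
u_a(x)=vx_3+o(|x|),\qquad v\ge0 .
\]

Suppose that $v>0$. By \eqref{up}, $u_a(x)\ge-C\omega(|x|)p_a(x)$. Therefore $p_a(x)\ge c/\log(1/|x|)$ for small $x$ in the cone $x_3<-|x|/2$. This contradicts \eqref{finite}.

Suppose that $v=0$. We construct a neutral state in $\cS_1$ with lower energy than $P$. For small $r$ let $Q_1$ be the periodic operator with fiber $|W(x)a\rangle\langle W(x)a|$ at $\xi_0+x$ for $|x-2re_3|<r$, and with fiber zero at all other momenta modulo $2\pi\Z^3$. Then $PQ_1=0$ and $\tau(Q_1)=r^3/(6\pi^2)$. By $u_a(x)=o(|x|)$ and by \eqref{K},
\[
\tau((H-\mu)Q_1)=o(r^4),\qquad X(Q_1)\ge cr^4 .
\]

The added charge is taken from just below the Fermi level. The function $\eps_j-\mu$ takes both signs, and by \eqref{loglip} it is H\"older continuous of order $1/2$. Fix a thin tube of parallel segments that lead from $\{\eps_j<\mu\}$ to $\{\eps_j>\mu\}$. For small $t$, each segment contains an interval of length $ct^2$ on which $\mu-t<\eps_j<\mu$. Hence $\tau(\chi_{[\mu-t,\mu)}(H))\ge ct^2$. Let
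\[
Q_2=\beta\chi_{[\mu-t,\mu)}(H),\qquad t=r^{5/4},
\]
with $\beta$ determined by $\tau(Q_2)=\tau(Q_1)$. Then $\beta\le Cr^{1/2}$, so $P+Q_1-Q_2$ is a neutral element of $\cS_1$. We have
\[
|\tau((H-\mu)Q_2)|\le Ctr^3=o(r^4),\qquad \|\rho_{Q_1}\|_\infty+\|\rho_{Q_2}\|_\infty\le Cr^3 .
\]
Split the integral \eqref{K} at $|\xi-\eta|=r^{5/6}$ and use \eqref{Parseval} for the outer part. This gives $K_{Q_2}\le C(\beta r^{5/6}+r^{3-5/3})\le Cr^{4/3}$, and so $X(Q_2)=o(r^4)$. Since $X^{1/2}$ is a norm, \eqref{expand} yields
\[
\EE(P+Q_1-Q_2)-\EE(P)\le-cr^4+o(r^4).
\]
This contradicts the minimality of $P$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{flat}}]
Let $1_-$ be the characteristic function of the half ball $\{|y|<r_0,\ y_3<0\}$. We compute $\nabla R1_-$ by the divergence theorem. Near $x=0$, the hemisphere contributes a smooth function. The flat disc contributes $-e_3\int_{\rm disc}|x-y|^{-2}$, which is $-2\pi e_3\log(1/|x_3|)$ plus a smooth function. Hence $R1_-(x)+2\pi x_3\log(1/|x_3|)$ is smooth near $0$.

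Let $g=1_--p$. Almost everywhere, $0\le g\le1$ and $g(y)=0$ unless $|y_3|\le d(|y|)$. A slab of width $2h$ meets a sphere of radius $s$ in an area of at most $4\pi sh$. By \eqref{Taylor} and \eqref{fixed} we therefore have, for $|x|\le r$,
\begin{equation}\label{second}
u(x)=2\pi\kappa\,x_3\log\frac1{|x_3|}+U(r)\cdot x+O\big(e_g(r)+r^{3/2}\big),
\end{equation}
where, by Lemma~\ref{blowup},
\[
\|U(r)\|\le C+C\int_{2r}^{r_0}\frac{d(s)}{s^2}\,ds=o\Big(\log\frac1r\Big).
\]
From $u(\pm re_i)\geq0$ we get $r\|U_i(r)\|\le C(e_g(r)+r^{3/2})$ for $i=1,2$. We now apply \eqref{second} at the points that enter the definition of $d(r)$. For all small $r$ the result is
\begin{equation}\label{recursion}
d(r)\log\frac1r\le C\big(e_g(r)+r^{3/2}\big).
\end{equation}
The bound on the area of a sphere in a slab also shows that, for any $h>0$ with $h\ge d(2r)$,
\begin{equation}\label{eg}
e_g(r)\le Ch\Big(1+\log_+\frac{3r}h\Big)+Cr^2\int_{2r}^{r_0}\frac{d(s)}{s^3}\,ds .
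\end{equation}

Let $A\geq1$ and $0<\sigma\le1/2$, and suppose that $d(s)\le As^{1+\sigma}$ for $2r\le s\le r_0$. Then \eqref{recursion} and \eqref{eg} with $h=A(2r)^{1+\sigma}$ give
\[
d(r)\le C_1\Big(\sigma+\frac1{\log(1/r)}\Big)Ar^{1+\sigma},
\]
where $C_1\geq1$ does not depend on $A$, $\sigma$ or $r$. Choose $\sigma=1/(2C_1)$. Then choose $r_1$ so small that \eqref{recursion} holds for $r\le r_1$ and $\log(1/r_1)\ge2C_1$. Finally let $A=r_1^{-\sigma}$. The bound $d(r)\le Ar^{1+\sigma}$ is trivial for $r\ge r_1$, and it follows for all smaller $r$ by induction over dyadic intervals.
\end{proof}

\section{Breaking the Periodicity}

\begin{proof}[\textbf{Proof of Theorem~\ref{main2}}]
By Lemma~\ref{upper} it suffices to find a neutral $\gamma\in\cS_L$ with $\EE(\gamma)<\EE(P)$. Let $\xi_\pm$ be tips in the directions $\pm n$, and let $W_\pm$, $u_\pm$ be the associated objects from Section~3. We may use the same $A$ and $\sigma$ for both. We have $\xi_--\xi_+\notin2\pi\Z^3$, since otherwise Proposition~\ref{flat} at $\xi_+$ would contradict the definition of a tip at $\xi_-$. Fix unit vectors $a_\pm$ and let $\psi_\pm(x)=W_\pm(x)a_\pm$. At both tips we use the coordinates $x=(x',x_3)$ with $x_3=x\cdot n$.

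For small $w>0$ let $\ell=\log(1/w)$, $\delta=w^{1+\sigma/2}$, and
\[
\Sigma=\big\{|x'|<w,\ \delta<-x_3<w^{1+\sigma/4}\big\},\qquad g(x)=\frac{1_\Sigma(x)}{|x_3|}.
\]
Then $\int g=\pi\sigma w^2\ell/4$. Choose $z\in\R^3$ with $|z|<\delta/2$ such that $k=\xi_--\xi_++z$ belongs to $(2\pi/L)\Z^3$ for some $L$, and $2k\notin2\pi\Z^3$.

Let $x\in\Sigma$. For small $w$, Proposition~\ref{flat} and \eqref{up} give
\[
u_+(x)<0\le u_+(x',0),\qquad u_-(x',\delta)<0<u_-(x+z).
\]
So the state $\psi_+(x)$ at the momentum $\xi_++x$ is occupied, and the state $\psi_-(x+z)$ at the momentum $\xi_++x+k$ is empty. Furthermore, each eigenvalue of $u_+$ has a zero within distance $3|x_3|$ of $x$, and each eigenvalue of $u_-$ has one within that distance of $x+z$. By \eqref{loglip},
\begin{equation}\label{cost}
\|u_+(x)\|+\|u_-(x+z)\|\le C|x_3|\ell .
\end{equation}

Let $T$ be the $\Z^3$-periodic operator with fiber $g(x)|\psi_-(x+z)\rangle\langle\psi_+(x)|$ at $\xi_++x$ for $x\in\Sigma$, and with fiber zero at all other momenta modulo $2\pi\Z^3$. Then $B=\Theta_kT$ satisfies $BP=B$ and $PB=0$. The operators
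\[
\gamma_t=e^{t(B-B^*)}Pe^{-t(B-B^*)}=P+t(B+B^*)+t^2(BB^*-B^*B)+O(t^3)
\]
are neutral elements of $\cS_L$. They arise from $P$ by rotating each of the above occupied Bloch waves towards its empty partner through the angle $tg(x)$. Since $g$ is bounded and $\psi_\pm$ are bounded in $H^2$, we may expand \eqref{expand} in $t$. A translation by $m\in\Z^3$ multiplies $B$ by the phase $e^{ik\cdot m}$, and $2k\notin2\pi\Z^3$. Hence the term linear in $t$ vanishes, and so do the cross terms between $B$ and $B^*$ in $D$ and $X$. We obtain
\begin{equation}\label{hessian}
\EE(\gamma_t)-\EE(P)=t^2\Big[\tau\big((H-\mu)(BB^*-B^*B)\big)+\alpha D(\rho_B)-\alpha X(B)\Big]+O(t^3).
\end{equation}

The constants in the following estimates do not depend on $w$ or $L$. By \eqref{cost}, the first term in the bracket is at most $C\ell\int g^2|x_3|\le Cw^2\ell^2$. The density $\rho_B$ is bounded by $C\int g$. Its frequencies lie in $k+2\pi\Z^3$ and thus stay away from zero. Hence $D(\rho_B)\le Cw^4\ell^2$.

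We compute $X(B)=X(T)$ from \eqref{K}. For $x,y\in\Sigma$ and small $w$, the continuity of $\psi_\pm$ gives $\operatorname{Re}\tr(T_{\xi_++x}^*T_{\xi_++y})\ge g(x)g(y)/2$. Parseval's identity and the $L^\infty$ bounds on $\psi_\pm$ give
\[
\sum_{k'\in2\pi\Z^3}\big|\tr(T_{\xi_++x}^*T_{\xi_++y+k'})\big|\le Cg(x)g(y).
\]
It follows that $X(B)\ge c\iint g(x)g(y)|x-y|^{-2}dxdy-Cw^4\ell^2$, where
\[
\iint\frac{g(x)g(y)}{|x-y|^2}\,dxdy\ge\Big(\frac{\sigma\ell}4\Big)^2\iint_{|x'|,|y'|<w}\frac{dx'dy'}{|x'-y'|^2+w^{2+\sigma/2}}\ge cw^2\ell^3 .
\]
The bracket in \eqref{hessian} is therefore at most $w^2(C\ell^2-c\ell^3)$. We fix $w$ so small that this is negative, and then take $t$ small.
\end{proof}

To reach $\alpha_0=1$ we need explicit eigenvalue bounds. Let $Z=q=1$, $\xi\in\Gamma^*$ and $s=\pi-\max_i|\xi_i|$. To describe the $\lambda_j(\xi)$ we may assume that $\xi_1\ge\xi_2\ge\xi_3\ge0$. In increasing order, the numbers $|\xi_i+2\pi m|$, $m\in\Z$, are $\xi_i,\,2\pi-\xi_i,\,2\pi+\xi_i,\dots$. We number them by $n_i=0,1,2,\dots$ and write $\lambda_{n_1n_2n_3}$ for the corresponding free eigenvalue. Then $\lambda_{n_1n_2n_3}\ge\pi^2|n|^2$ and
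\begin{equation}\label{free}
\begin{gathered}
\lambda_1=\lambda_{000}=|\xi|^2,\qquad\lambda_2=\lambda_{100}=|\xi|^2+4\pi s,\qquad\lambda_{010}\ge2\pi^2+2s^2,\\
\lambda_{110}\ge2(\pi+s)^2,\qquad\lambda_{001}\ge\tfrac83\pi^2,\qquad\lambda_{101},\,\lambda_{011},\,\lambda_{111}\ge3\pi^2 .
\end{gathered}
\end{equation}
In particular $\lambda_3\geq2\pi^2$. We also use the classical lattice sums
\[
\sum_{\Z^3\setminus0}|m|^{-4}<16.533,\quad\sum_{\Z^3\setminus0}|m|^{-8}<6.95,\quad
\sum_{\Z^2\setminus0}|m|^{-4}<6.027,\quad\sum_{\Z\setminus0}|m|^{-4}<2.165 .
\]
The first two are tabulated in \cite{JI}. The third is $4\zeta(2)$ times Catalan's constant, and the fourth is $2\zeta(4)$. They imply
\begin{equation}\label{octant}
\sum_{n\in\N_0^3,\ |n|\ge2}|n|^{-4}<\tfrac18(16.533+3\cdot6.027+3\cdot2.165)-3-\tfrac34-\tfrac19<1.28 .
\end{equation}

\begin{lemma}\label{explicit}
Let $Z=q=1$, $\alpha\le1$ and $t<2\pi^2$. Suppose that $0<\theta<1/1.3$ satisfies
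\[
\theta^2\ge\frac1{(2\pi^2+2s^2-t)^2}+\frac1{(2(\pi+s)^2-t)^2}+\frac1{(8\pi^2/3-t)^2}+\frac3{(3\pi^2-t)^2}+0.053,
\]
and let $y\ge0.27\,\theta/(1-1.3\,\theta)$. Then, at the point $\xi$:
\begin{itemize}
\item[(i)] $\eps_3>t-3.05$;
\item[(ii)] $\eps_2>t-3.05$ if $\lambda_2>t+y$;
\item[(iii)] $\eps_1>t-3.05$ if $\lambda_1>t+y$ and $(\lambda_1-t-y)(\lambda_2-t-y)>(y+1/\pi)^2$.
\end{itemize}
For $t\le15.1$ and all $\xi\in\Gamma^*$ one may take $\theta^2=0.169$ and $y=0.24$.
\end{lemma}

\begin{proof}
By \eqref{UK}, $H\ge-\Delta-\alpha G-3.05$. So we count the nonpositive eigenvalues of $(-i\nabla+\xi)^2-\alpha G-t$. In the basis of plane waves, $G$ has zero diagonal and off-diagonal entries $(\pi|m-m'|^2)^{-1}$, where $m,m'\in\Z^3$. We order this basis by energy and put $d_j=\lambda_j-t$. By \eqref{free} and \eqref{octant} we have $\sum_{j\ge3}d_j^{-2}\le\theta^2$. Here we used that $\pi^2|n|^2-t\ge\pi^2|n|^2/2$ for $|n|\ge2$, and that $4\cdot1.28/\pi^4<0.053$. The inequalities of Young and Cauchy-Schwarz give
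\[
\sum_{j,j'\ge3}\frac{|G_{jj'}|^2}{d_jd_{j'}}\le\frac{16.533}{\pi^2}\theta^2\le(1.3\,\theta)^2,\qquad
\sum_{j\ge3}\frac{|G_{ij}|^2}{d_j}\le\frac{\sqrt{6.95}}{\pi^2}\theta\le0.27\,\theta\quad(i=1,2).
\]
Hence the block $j\ge3$ of our operator is bounded below by $(1-1.3\,\theta)\operatorname{diag}(d_j)>0$. Its Schur complement is a $2\times2$ matrix with diagonal entries at least $d_i-y$, and with off-diagonal entries of modulus at most $y+1/\pi$. This proves (i)--(iii). The last claim follows by inserting $s=0$ and $t=15.1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main1}}]
We verify the hypothesis of Theorem~\ref{main2}. Let $k_F=(6\pi^2Z/q)^{1/3}$, so that $\tau(\chi_{(-\infty,k_F^2]}(-\Delta))=Z$.

\emph{General $Z$ and $q$.} By Proposition~\ref{eigenvalues} and \eqref{EL}, as $\alpha\to0$ we have $\eps_j\to\lambda_j$ uniformly in $\xi$ and $\mu\to k_F^2$, for any choice of minimizers. Choose a unit vector $n$ such that $|k_Fn+k|\ne k_F$ for all $0\neq k\in2\pi\Z^3$. Then there are an index $j$ and a small closed ball $U$ centered at $k_Fn$ on which $\lambda_j(\xi)=|\xi|^2$ and, if $j>1$, $\lambda_{j-1}(\xi)\le k_F^2-c$. For small $\alpha$ it follows that $\eps_{j-1}<\mu$ on $U$, that $\inf\eps_j<\mu$, and that the compact set $U\cap\{\eps_j\le\mu\}$ lies between the sets $U\cap\{|\xi|\le k_F\pm o(1)\}$. A point of this compact set that maximizes $\xi\cdot n$ tends to $k_Fn$ as $\alpha\to0$. So it is interior to $U$ for small $\alpha$, and it is then a tip in the direction $n$. The same argument applies to $-n$.

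\emph{The case $Z=q=1$, $\alpha\le1$.} We first show that
\begin{equation}\label{mu}
11.75<\mu<15.84 .
\end{equation}
By \eqref{UK}, $H\le-\Delta+\alpha(G*\rho_P-G)$. On the span of the two lowest plane waves, the right side is the matrix
\begin{equation}\label{two}
\begin{pmatrix}\lambda_1&v\\ \bar v&\lambda_2\end{pmatrix},\qquad|v|\le2/\pi .
\end{equation}
Hence $\eps_j\le\lambda_j+2/\pi$ for $j=1,2$. Since $k_F^2<15.2<\lambda_3$, neutrality implies $\mu\le k_F^2+2/\pi<15.84$.

For the lower bound we apply Lemma~\ref{explicit} with $t=14.8$ and $y=0.24$. The number of $j$ with $\eps_j(\xi)\le11.75$ is at most the number of $j$ with $\lambda_j(\xi)\le15.04$, plus one if $\xi$ belongs to
\[
Y=\big\{\xi\in\Gamma^*:\ \lambda_1>15.04,\ (\lambda_1-15.04)(\lambda_2-15.04)\le0.56^2\big\}.
\]
On $Y$ we have $\lambda_2-15.04\le0.56+4\pi^2<40.1$. Divide $\Gamma^*$ into the six pyramids over its faces. By \eqref{free} and cylindrical coordinates, the image of Lebesgue measure on one pyramid under $\xi\mapsto(\lambda_1,\lambda_2)$ has density at most $1/4$. Thus
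\[
|Y|\le\frac64\cdot0.56^2\Big(\frac12+\log\frac{40.1}{0.56}\Big)<2.3 .
\]
Since $\frac{4\pi}3\,15.04^{3/2}+2.3<247<(2\pi)^3$, we obtain $\tau(\chi_{(-\infty,11.75]}(H))<1$. This completes the proof of \eqref{mu}.

Now let $t=\mu+3.05<18.89$, and define $s_0>0$ by $(\pi+s_0)^2=\mu-0.12$. By \eqref{mu}, $4\pi s_0>3.37$ and $s_0<0.824$. Consider the pyramid
\[
U=\{\xi:\ |\xi_2|,|\xi_3|\le\xi_1\le\pi-s_0\}.
\]
On $U$ we have $s\ge s_0$, and therefore
\[
2\pi^2+2s^2-t\ge(\pi-s_0)^2-3.17>2.2,\qquad2(\pi+s)^2-t\geq\mu-3.29>8.4 .
\]
So Lemma~\ref{explicit} applies on $U$ with $\theta^2=0.32$ and $y=0.6$. If $t\le15.1$ we take $y=0.24$ instead. If $t>15.1$, then $(\pi+s_0)^2>11.93$ and $4\pi s_0>3.9$. In both cases,
\begin{equation}\label{margin}
4\pi s_0>3.05+y .
\end{equation}

Let $U'=U\cap\{\eps_2\le\mu\}$. At the center $(\pi-s_0,0,0)$ of the base of $U$ we have $\eps_2<\mu$, by \eqref{two} and because $0.12\,(0.12+3.37)>(2/\pi)^2$. Hence $U'$ contains points with $\xi_1<\pi-s_0$. By Lemma~\ref{explicit}(ii), $\lambda_2\le t+y$ on $U'$. On the lateral faces of $U$ the two largest $|\xi_i|$ coincide, so that $\lambda_2\ge2\pi^2+2s^2>t+2.2$. Thus $U'$ does not meet these faces.

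A point $\xi_0\in U'$ that minimizes $\xi_1$ is therefore interior to $U$. It satisfies $\eps_2(\xi_0)=\mu$, and $\eps_2>\mu$ at nearby points with smaller first coordinate. By \eqref{two}, \eqref{free} and \eqref{margin},
\[
\eps_1(\xi_0)\le\lambda_1(\xi_0)\le t+y-4\pi s_0<\mu .
\]
So $\xi_0$ is a tip in the direction $(-1,0,0)$. The pyramid $-U$ yields a tip in the direction $(1,0,0)$.
\end{proof}

\section{Dilute Crystals with Closed Shells}

In this section $Z=q=1$, $\alpha$ is large, and constants do not depend on $\alpha$ or $L$. Norms of $\Z^3$-periodic functions are taken over one cell.

Fix a smooth radial probability density $\varsigma$ supported in $|x|\le1/8$. Let $v_l=\varsigma*\varsigma*|x|^{-1}$ and $v_s=|x|^{-1}-v_l$. The function $v_l$ is bounded and of positive type. By Newton's theorem, $v_s$ is nonnegative and supported in $|x|\le1/4$. Let $X_l$ be defined like $X$, with $v_l$ in place of $1/|x|$. We set
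\[
h=-\Delta-\alpha\sum_{n\in\Z^3}v_s(\cdot-n),\qquad\nu_\gamma=\varsigma*\Big(\rho_\gamma-\sum_{n\in\Z^3}\delta_n\Big),
\]
\[
J(A,B)=\fint dx\int v_s(x-y)\big(A(x,x)B(y,y)-A(x,y)B(y,x)\big)\,dy .
\]
Splitting the Fourier coefficients of the Coulomb potential in the same way gives, for neutral $\gamma\in\cS_L$,
\begin{equation}\label{Ewald}
\EE(\gamma)=\tau(h\gamma)+\frac\alpha2\big[J(\gamma,\gamma)-X_l(\gamma)+D(\nu_\gamma)-v_l(0)\big].
\end{equation}
If $L=1$, the last three terms in the bracket are bounded. The functions $\phi=G*\nu_P$, $\nabla\phi$ and $\Phi=\varsigma*\phi$ are bounded as well, and
\begin{equation}\label{Hsplit}
H=h+\alpha U_s+\alpha(\Phi-K_l).
\end{equation}
Here $K_l$ has the kernel $v_l(x-y)P(x,y)$ and norm at most $v_l(0)$. The operator $U_s\geq0$ is $v_s*\rho_P$ minus the operator with kernel $v_s(x-y)P(x,y)$, so that $\tau(U_sA)=J(P,A)$.

Let $\theta$ be a smooth cutoff that equals $1$ for $|x|\le1/4$ and $0$ for $|x|\ge1/3$, with $\sqrt{1-\theta^2}$ smooth. Let $\ph$ be the normalized multiple of $\theta(x)e^{-\alpha|x|/2}$, and let $P_0$ be the projection onto the span of its translates by $\Z^3$. The two lowest levels of $-\Delta-\alpha/|x|$ are $-\alpha^2/4$ and $-\alpha^2/16$. Hence the IMS localization formula gives
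\begin{equation}\label{h}
h\ge-\frac{\alpha^2}4+\frac{3\alpha^2}{16}(1-P_0)-C,\qquad\langle\ph,h\ph\rangle\le-\frac{\alpha^2}4+C\alpha .
\end{equation}
The supports of distinct translates of $\ph$ are more than $1/4$ apart. Direct and exchange terms therefore cancel in
\begin{equation}\label{cancel}
J(P_0S,P_0S)=0
\end{equation}
for $S=1$, and also for every $L\Z^3$-periodic operator $S$ with $\|S\|_\tau<\infty$.

\begin{lemma}\label{closed}
For large $\alpha$, $P$ is the spectral projection onto the lowest band of $H$. With $\mu_0=-\alpha^2/8$ and $P^\perp=1-P$,
\begin{equation}\label{gap}
P(\mu_0-H)P\ge\frac{\alpha^2}{20}P,\qquad P^\perp(H-\alpha U_s-\mu_0)P^\perp\ge\frac{\alpha^2}{20}P^\perp .
\end{equation}
Moreover, for all $L\Z^3$-periodic operators $S$,
\begin{equation}\label{small}
|J(PS,PS)|\le C\alpha^{3/4}\|S\|_\tau^2 .
\end{equation}
\end{lemma}

\begin{proof}
From $\EE(P)\le\EE(P_0)$, $J(P,P)\geq0$ and \eqref{Ewald}--\eqref{cancel} we get $\tau(hP)\le-\alpha^2/4+C\alpha$. By \eqref{h}, $\tau((1-P_0)P)\le C/\alpha$. Since $P^2\le P\le\sqrt P$, it follows that
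\begin{equation}\label{close}
\|P-P_0\|_\tau+\|\sqrt P-P_0\|_\tau\le C\alpha^{-1/2},\qquad
\|\rho_P-\rho_{P_0}\|_1\le2\|\sqrt P-P_0\|_\tau\le C\alpha^{-1/2}.
\end{equation}
Inequality \eqref{h} with $2\alpha$ in place of $\alpha$ shows that $h\ge-\Delta/2-C\alpha^2$. Thus $\tau(-\Delta P)\le C\alpha^2$ and $\|\sqrt{\rho_P}\|_6\le C\alpha$. The same bounds hold for $P_0$.

For a $\Z^3$-periodic operator $A$ let $m_A(x)=\|A(x,\cdot)\|_{L^2(\R^3)}$. Then $m_P\le\sqrt{\rho_P}$ and $m_{P_0}=\sqrt{\rho_{P_0}}$. Interpolation between $L^2$ and $L^6$ gives
\[
\|m_P\|_3+\|m_{P_0}\|_3\le C\alpha^{1/2},\qquad\|m_{P-P_0}\|_3\le C\alpha^{1/4}.
\]
We have $|(AS)(x,y)|\le m_A(x)\|S(\cdot,y)\|_{L^2(\R^3)}$. We apply the Hardy-Littlewood-Sobolev and H\"older inequalities to each pair of equal or adjacent cells and find
\[
|J(AS,BS)|\le C\|m_A\|_3\|m_B\|_3\|S\|_\tau^2 .
\]
Together with \eqref{cancel} and bilinearity this proves \eqref{small}.

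Next, $\langle\ph,U_s\ph\rangle=J(P-P_0,P_0)$. By \eqref{close}, this is at most
\[
\|v_s*\rho_{P_0}\|_\infty\|\rho_P-\rho_{P_0}\|_1+\Big(\iint\frac{\ph(x)^2\ph(y)^2}{|x-y|^2}\,dxdy\Big)^{1/2}\|P-P_0\|_\tau\le C\alpha^{1/2}.
\]
Neither $h$ nor $U_s$ couples distinct translates of $\ph$. Hence $P_0HP_0\le(-\alpha^2/4+C\alpha^{3/2})P_0$, while $H\ge h-C\alpha$. The fibers of $P_0$ have rank one, so the min-max principle and \eqref{h} give
\[
\eps_1(\xi)\le-\frac{\alpha^2}4+C\alpha^{3/2},\qquad\eps_2(\xi)\ge-\frac{\alpha^2}{16}-C\alpha .
\]
By \eqref{EL} and $\tau(P)=1$, the operator $P$ is the projection onto the lowest band, and the first inequality in \eqref{gap} follows.

The bound on $\eps_1$ and \eqref{h} also give $\|P(1-P_0)P\|\le C\alpha^{-1/2}$. For projections with fibers of rank one, this norm equals $\|P^\perp P_0P^\perp\|$. Using \eqref{h} once more we obtain $P^\perp hP^\perp\ge(-\alpha^2/16-C\alpha^{3/2})P^\perp$. In view of \eqref{Hsplit}, this proves the second inequality in \eqref{gap}.
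\end{proof}

We now replace the convex term $D(\nu_\gamma)$ in \eqref{Ewald} by its tangent at $P$. For $\gamma\in\cS_L$ of arbitrary charge let
\[
\FF(\gamma)=\tau\big((h+\alpha\Phi-\mu_0)\gamma\big)+\frac\alpha2\big[J(\gamma,\gamma)-X_l(\gamma)\big].
\]
For neutral $\gamma$ we have $\frac12D(\nu_\gamma)\ge\fint\phi\,\nu_\gamma-\frac1{8\pi}\fint|\nabla\phi|^2$, with equality at $P$. Hence
\begin{equation}\label{tangent}
\EE(\gamma)\ge\FF(\gamma)+c_*,\qquad\EE(P)=\FF(P)+c_*,
\end{equation}
where $c_*=\mu_0-\alpha\big[\Phi(0)+\frac1{8\pi}\fint|\nabla\phi|^2+\frac12v_l(0)\big]$.

\begin{proposition}\label{stable}
For large $\alpha$, all $L$ and all $\gamma\in\cS_L$,
\[
\FF(\gamma)\ge\FF(P)+\frac{\alpha^2}{40}\|\gamma-P\|_\tau^2 .
\]
\end{proposition}

\begin{proof}
Let $Q=\gamma-P$, $Q_+=P^\perp\gamma P^\perp$ and $Q_-=P(1-\gamma)P$. Then $Q_\pm\geq0$, and $\gamma^2\le\gamma$ implies $\|Q\|_\tau^2\le\tau(Q_++Q_-)$. By \eqref{Hsplit},
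\[
\FF(\gamma)-\FF(P)=\tau\big((H-\mu_0)(Q_+-Q_-)\big)+\frac\alpha2\big[J(Q,Q)-X_l(Q)\big].
\]
On the two-particle space let $\Xi=1-P\otimes P$. Then
\[
\Xi(Q\otimes Q)\Xi+Q_+\otimes P+P\otimes Q_+=\Xi(\gamma\otimes\gamma)\Xi\ge0 .
\]
We multiply by $v_s(x-y)\geq0$ and take the trace per unit volume over antisymmetric functions. The result is
\[
J(Q,Q)-2\operatorname{Re}J(PQ,PQ)+J(PQP,PQP)+2\tau(U_sQ_+)\ge0 .
\]
By \eqref{small} with $S=Q$ and $S=QP$, it follows that $J(Q,Q)\ge-2\tau(U_sQ_+)-C\alpha^{3/4}\|Q\|_\tau^2$. We also have $X_l(Q)\le v_l(0)\|Q\|_\tau^2$. Therefore \eqref{gap} gives
\[
\FF(\gamma)-\FF(P)\ge\frac{\alpha^2}{20}\tau(Q_++Q_-)-C\alpha^{7/4}\|Q\|_\tau^2\ge\frac{\alpha^2}{40}\|Q\|^2_\tau.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main3}}]
Inequality \eqref{coercive}, and hence the uniqueness of $P$, follows from \eqref{tangent} and Proposition~\ref{stable}. By Lemma~\ref{upper} it remains to bound $E_N(\gamma)$ from below, for $\gamma$ admissible for $I_N$. We keep $\alpha$ fixed. All errors $o(N^3)$ below are uniform in $\gamma$.

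Choose smooth functions with $\chi^2+\eta^2=1$ and $|\nabla\chi|+|\nabla\eta|\le CN^{-1/2}$, such that $\chi=1$ on $[0,N+1]^3$ and $\chi$ is supported in a cube of side $N+O(\sqrt N)$. Let $\zeta$ be a cutoff with bounded gradient that equals $1$ within distance $1$ of that cube and vanishes beyond distance $2$. Let $\tilde\gamma\in\cS_L$ be the sum of the translates of $\chi\gamma\chi$ by $L\Z^3$. Here $L=N+O(\sqrt N)$ is chosen so that the supports of the translates are at least $1$ apart.

We split $E_N(\gamma)$ as in \eqref{Ewald}. With $\nu=\varsigma*(\rho_\gamma-\sum_{n\in\Lambda_N}\delta_n)$, the long-range direct term satisfies
\begin{align*}
\frac12\iint\frac{\nu(x)\nu(y)}{|x-y|}\,dxdy&\ge\int\zeta\phi\,\nu-\frac1{8\pi}\int|\nabla(\zeta\phi)|^2\\
&\ge\int\Phi\chi^2\rho_\gamma-C\int\eta^2\rho_\gamma-N^3\Big[\Phi(0)+\frac1{8\pi}\fint|\nabla\phi|^2\Big]-o(N^3).
\end{align*}
In the other terms we replace $\gamma$ by $\chi\gamma\chi$. By the IMS formula, this raises the kinetic energy by at most $CN^2$. It does not raise the short-range repulsion, whose integrand is nonnegative. It leaves the short-range attraction unchanged, and including the nuclei outside $\Lambda_N$ only lowers that term. The long-range exchange energy changes by at most $C\alpha\int\eta^2\rho_\gamma$. Finally, $N^3=\tr(\chi\gamma\chi)+\int\eta^2\rho_\gamma$. Altogether,
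\[
E_N(\gamma)\ge L^3\FF(\tilde\gamma)+N^3c_*+\Big(\frac{\alpha^2}8-C\alpha\Big)\int\eta^2\rho_\gamma-o(N^3).
\]
By Proposition~\ref{stable} and \eqref{tangent},
\[
E_N(\gamma)\ge N^3I_\per+\frac{\alpha^2}{40}L^3\|\tilde\gamma-P\|_\tau^2-o(N^3).
\]
This proves \eqref{conj}. It also proves the convergence of the kernels, since $\tilde\gamma(x,y)=\gamma(x,y)$ for $x,y\in[0,N]^3$.
\end{proof}

\section{Appendix}

A sharp truncation of a periodic state may create surface charges whose energy is proportional to the volume. The following lemma avoids this by a slowly varying cutoff, so that no symmetry of the density is required.

\begin{lemma}\label{upper}
For every $L$ and every neutral $\gamma\in\cS_L$ we have $\limsup_{N\to\infty}N^{-3}I_N\le\EE(\gamma)$.
\end{lemma}

\begin{proof}
Fix a projection of rank $Z$ onto smooth radial functions supported in $|x|<1/2$. Let $\gamma_0$ and $\gamma_0^N$ be the sums of its translates over $\Z^3$ and $\Lambda_N$, respectively. These neutral atoms do not interact, by Newton's theorem. Their potentials add up to a periodic function $\Phi_0$ that differs from $G*\rho_{\gamma_0}-ZG$ by a constant. By neutrality, the classical electrostatic energy of one atom is therefore
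\[
e_0=\frac12\fint\Phi_0\rho_{\gamma_0}-\frac Z2\lim_{x\to0}\Big(\Phi_0(x)+\frac Z{|x|}\Big)
=-Z\fint G\rho_{\gamma_0}+\frac12D(\rho_{\gamma_0})+\frac{Z^2M}2 .
\]
With $f=\rho_\gamma-\rho_{\gamma_0}$, which has mean zero, it follows that
\begin{equation}\label{e0}
\EE(\gamma)=\tau(-\Delta\gamma)+\alpha\Big[e_0+\fint\Phi_0f+\frac12D(f)-\frac12X(\gamma)\Big].
\end{equation}

Choose smooth functions with $\chi^2+\eta^2=1$, where $\chi\in C_0^\infty((0,1)^3)$ equals $1$ on a cube of volume $1-\epsilon$. Let $\chi_N=\chi(\cdot/N)$, $\eta_N=\eta(\cdot/N)$, $g=\chi_N^2$, and
\[
\gamma_N=\chi_N\gamma\chi_N+\eta_N\gamma_0^N\eta_N .
\]
Then $0\le\gamma_N\le1$, and $\rho_{\gamma_N}=\rho_{\gamma_0^N}+gf$ for large $N$. The kinetic energy satisfies
\[
N^{-3}\tr(-\Delta\gamma_N)\to\tau(-\Delta\gamma)\int\chi^2+\tau(-\Delta\gamma_0)\Big(1-\int\chi^2\Big).
\]
Restricting both variables to the cube where $\chi_N=1$ shows that
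\[
\iint\frac{|\gamma_N(x,y)|^2}{|x-y|}\,dxdy\ge(1-\epsilon)N^3X(\gamma)-o(N^3).
\]
The classical electrostatic energy equals $N^3e_0+\int\Phi_0gf+\frac12\|gf\|_{\rm C}^2$, where $\|\cdot\|_{\rm C}$ is the Coulomb norm on $\R^3$. Write $4\pi f=-\Delta u$ with $u$ periodic. Then
\[
4\pi gf=-\Delta(gu)+2\operatorname{div}(u\nabla g)-u\Delta g .
\]
The last two terms have Coulomb norm at most $C(\|u\nabla g\|_2+\|u\Delta g\|_{6/5})=O(N^{1/2})$. Hence $N^{-3}\|gf\|^2_{\rm C}\to D(f)\int\chi^4$. Comparing with \eqref{e0}, we obtain
\[
\limsup_{N\to\infty} N^{-3}E_N(\gamma_N)\le\EE(\gamma)+C\epsilon .
\]

Finally, $\tr\gamma_N-ZN^3=\int gf$ decays faster than any power of $N$. We remove this defect by taking a convex combination of $\gamma_N$ with the state obtained from $\gamma_0^N$ by adding or deleting one orbital. This changes the energy by $o(1)$. Letting $\epsilon\to0$ completes the proof.
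\end{proof}

\emph{Remark.} In \cite{CLL,GL}, the existence of $P$ and equation \eqref{EL} are stated for $q=1$ in a fixed system of units. They hold for all $Z$, $q$ and $\alpha$ by the following standard argument. By \eqref{UK}, a minimizing sequence has bounded kinetic energy. Along a weakly convergent subsequence the densities converge in $L^2$, and the kernels are bounded in $H^1([0,1]^3\times\R^3)$. Then $X$ converges, by Rellich's theorem, Hardy's inequality and the decay of $1/|x|$. The kinetic energy is lower semicontinuous, so the limit $P$ is a minimizer. Since the neutral elements of $\cS_1$ form a convex set, $P$ also minimizes $\gamma\mapsto\tau(H\gamma)$ on this set, and this gives \eqref{EL}.

\end{document}
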